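# Algebraic independence of the Seiberg–Witten characteristic classes and rational homological instability in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that infinitely many Seiberg–Witten characteristic classes of a single simply connected 4-manifold can be algebraically independent. Their products give rational classes on the classifying space of the full diffeomorphism group. We deduce that homological stability fails over $\mathbb Q$ for every closed simply connected smooth 4-manifold, in every even degree at least four. We also show that the mapping class group of $K3\#(S^2\times S^2)$ has infinite-dimensional rational homology in every positive even degree.

## 1. Introduction

Manifolds are smooth and oriented. Write $S=S^2\times S^2$, and let $X^\circ$ be $X$ with an open ball removed. Put $\mathrm{MCG}(X)=\pi_0\mathrm{Diff}^+(X)$, and let $\mathrm{TDiff}(X)$ be the group of diffeomorphisms acting trivially on homology. Extension by the identity defines the *stabilization map*
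$$B\mathrm{Diff}_\partial(X^\circ)\longrightarrow B\mathrm{Diff}_\partial((X\#S)^\circ).$$

Konno [Ko1] constructed characteristic classes $\mathbb{SW}(c)$ of 4-manifold bundles as gauge-theoretic analogues of the Miller–Morita–Mumford classes, and showed that they can be nonzero mod 2. For surfaces, the basic theorems are Harer's homological stability [Ha] and the stable algebraic independence of the Miller–Morita–Mumford classes [Mi, Mo]. For simply connected manifolds of even dimension at least six, stability holds [GRW], the homology of $B\mathrm{Diff}$ is finitely generated in each degree [BKK], and the total rational homology of the mapping class group is finite-dimensional [Su].

The best previous results in dimension four are the following; see the survey [Ko3].

* Konno and Lin [KL] proved that integral homological stability fails in every positive degree. Their unstable classes are 2-torsion.
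* Baraglia [Ba] and Konno [Ko2] found simply connected 4-manifolds with infinitely generated mapping class groups. For each $k>0$, Konno used mod 2 classes to find a manifold, depending on $k$, with $H_k(B\mathrm{Diff};\mathbb Z)$ infinitely generated.
* Auckly and Ruberman [AR] found $\mathbb Z^\infty$ summands in $H_k(B\mathrm{TDiff}(X))$, for $k$ in a bounded range depending on $X$. They posed the problem of showing that stability for $B\mathrm{Diff}$ fails rationally.

The difficulty is that the Seiberg–Witten classes are twisted by the orientation character of $H^+(X)$. A product of an even number of them is untwisted. We construct bundles on which arbitrarily long products are nonzero.

When $H^2$ is torsion-free we identify a spin$^c$ structure with its Chern class $c$, which has formal dimension $(c^2-2\chi-3\sigma)/4$. We write $SW(M)=\sum SW(M,c)e^c$, summed over the $c$ of formal dimension zero. A *nucleus* is a regular neighbourhood of a cusp fibre and a section in an elliptic $K3$ surface.

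Call a closed simply connected 4-manifold $M$ **admissible** if it contains three disjoint nuclei and $SW(M)\ne0$. The $K3$ surface is admissible [GM].

**Theorem A.** *Let $M$ be admissible, $d\ge1$ and $X=M\#dS$. There are spin$^c$ structures $c_1,c_2,\dots$ of formal dimension $-d$ such that the classes $\mathbb{SW}(c_j)\in H^d(B\mathrm{TDiff}(X);\mathbb Q)$ freely generate a graded-commutative algebra. If $d=1$, then $\pi_0\mathrm{TDiff}(X)$ contains free abelian subgroups of every finite rank.*

**Theorem B.** *Let $X=M\#dS$ be as above. Let $r\geq 4$ be even and put $k=rd$. If $M=K3$, we also allow $r=2$. Then $H_k(B\mathrm{Diff}_\partial(X^\circ);\mathbb Q)$ contains an infinite-dimensional subspace which*

1. *injects into $H_k(B\mathrm{Diff}^+(X);\mathbb Q)$, and into $H_k(\mathrm{MCG}(X);\mathbb Q)$ if $d=1$;*
2. *maps to zero in $H_k(B\mathrm{Homeo}_\partial(X^\circ);\mathbb Q)$, and maps to zero under one stabilization;*
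3. *meets the image of stabilization only in zero, for every decomposition $X\cong X'\#S$.*

In particular, $H_k(\mathrm{MCG}(K3\#S);\mathbb Q)$ is infinite-dimensional for every even $k>0$.

**Theorem C.** *Let $X_0$ be any closed simply connected 4-manifold, and put $X_n=X_0\#nS$. There is an $n_0$ such that, for all $n\ge n_0$, the conclusions of Theorem B hold for $X_n$*

* *with $d=1$, hence in every even degree $k\ge4$, if $b^+(X_n)$ is even;*
* *with $d=2$, hence in every degree $k\ge 8$ divisible by four, if $b^+(X_n)$ is odd.*

*Consequently, for every $n\ge n_0$ and every even $k\geq4$, the stabilization map*
$$H_k(B\mathrm{Diff}_\partial(X_n^\circ);\mathbb Q)\longrightarrow H_k(B\mathrm{Diff}_\partial(X_{n+1}^\circ);\mathbb Q)$$
*has infinite-dimensional kernel or cokernel.*

The bound $n_0$ does not depend on $k$. We obtain nothing about the rational homology of $B\mathrm{Diff}$ in odd degrees, and in degree two we treat only $K3\#S$.

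**Idea of the proof.** We obtain $X$ from a manifold with $b_1=d$ by surgery on $d$ circles. The Seiberg–Witten class of an $X$-bundle then measures how the holonomy of monopoles around these circles winds over the base (§3). We perform knot surgery on arbitrarily many parallel tori and move these tori independently around loops (§4). Each torus contributes its own monopole charge to the winding (§5). The tori are homologous, so their number is not limited by $b_2(X)$.

## 2. The characteristic classes

Let $X$ be closed, with $H_1(X;\mathbb Z)=0$ and $b^+(X)\ge d+2$. Let $\Lambda$ be the free abelian group on the spin$^c$ structures of formal dimension $-d$. A diffeomorphism acts on $\Lambda$ by the induced permutation, multiplied by the sign of its action on orientations of $H^+(X)$.

Choose generic fibrewise metrics and perturbations over the $(d+1)$-skeleton of $B\mathrm{Diff}^+(X)$. To each $d$-cell assign $\sum_c\#\mathcal M_c\cdot c\in\Lambda$, where $\mathcal M_c$ is the parametrized moduli space over that cell. This sum is finite: over the cell $\|F_A^+\|_{L^2}$ is bounded and $c^2$ is fixed, so $\|F_A\|_{L^2}$ is bounded.

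The one-dimensional moduli spaces show that this cochain is a cocycle, and that its class
$$\mathbb{SW}\in H^d(B\mathrm{Diff}^+(X);\Lambda)$$
is independent of choices. This is the construction of [Ko1] and [KL, §2], without summing over $c$. On $B\mathrm{TDiff}(X)$ its components are Konno's classes $\mathbb{SW}(c)$. On a closed $d$-dimensional base they evaluate to the usual families invariants.

Let $r$ be even, and let $\Omega\subset H^2(X;\mathbb Z)^r$ be invariant under isometries. Its indicator function defines an invariant homomorphism $\Lambda^{\otimes r}\to\mathbb Z$. Applying this to $\mathbb{SW}^r$ gives an untwisted class
$$\Theta_\Omega\in H^{rd}(B\mathrm{Diff}^+(X);\mathbb Z).$$
For a bundle over a compact base with homologically trivial monodromy,
$$\Theta_\Omega=\sum_{(c_1,\dots,c_r)\in\Omega}\mathbb{SW}(c_1)\cdots\mathbb{SW}(c_r).\tag{1}$$
If $d=1$, then $\mathbb{SW}$ is pulled back from the fundamental group $\mathrm{MCG}(X)$, as is every degree-one class. Hence so is $\Theta_\Omega$.

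**Lemma 2.1** (cf. [KL]). *The class $\Theta_\Omega$ vanishes on every homology class in the image of stabilization.*

*Proof.* Such a class is carried by a bundle over a finite complex which is a fibrewise connected sum with a trivial $S$-bundle. Give $S^\circ$ a cylindrical-end metric of positive scalar curvature and a small generic compactly supported perturbation. It then has no finite-energy solution in any spin$^c$ structure. Indeed, the Weitzenböck formula excludes irreducibles, and $b^+(S)=1$ lets us avoid the countably many walls.

Since $c^2$ is fixed, solutions on the fibres have uniformly bounded energy as the neck is stretched. A sequence of them would yield a solution on $S^\circ$. So all the moduli spaces are empty for a long neck. ∎

## 3. Surgery on a family of circles

Let $E'\to B$ be a bundle over a closed oriented $d$-manifold. Assume that its fibre $M'$ is a closed 4-manifold with $b^+>d+1$, and that the monodromy on $H^2$ is trivial. Suppose that $E'$ contains a subbundle $B\times\coprod_d(S^1\times D^3)$ whose cores form a basis of $H_1(M';\mathbb Z)\cong\mathbb Z^d$. Fibrewise surgery gives a bundle $E\to B$ with fibre $X$.

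Let $W$ be the exterior of the circles. Mayer–Vietoris gives
$$H^1(W)\cong H^1(\partial W),\qquad H^2(M')\cong H^2(W)\cong H^2(X),$$
and the latter identification preserves intersection forms. A class $c$ of formal dimension $0$ on $M'$ has formal dimension $-d$ on $X$.

The parametrized moduli space $\mathcal M_c$ of $E'$ is a closed oriented $d$-manifold. Holonomy of the determinant connection around the circles defines $\mathrm{hol}\colon\mathcal M_c\to T^d$. By cobordism, its degree is independent of choices.

**Proposition 3.1.** *For the bundle $E$ we have $2^d\langle\mathbb{SW}(c),[B]\rangle=\pm\deg(\mathrm{hol})$, with a sign independent of $c$.*

The unparametrized formula is due to Ozsváth and Szabó [OS], and Qiu [Qi] treats families with one circle. We give a proof of the version we need.

*Proof.* **Step 1: the equations.** The two caps $S^1\times D^3$ and $D^2\times S^2$ have metrics of positive scalar curvature, invariant under $\mathbb G=S^1\times SO(3)$, with the same product collar. Give each cap the spin structure whose boundary value extends over $D^2\times S^2$.

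Let $Z_T$ be either closed manifold, with necks $[0,T]\times\partial W$ inserted. Let $Z_\infty$ be $W$ with cylindrical ends. The neck coordinate $t$ extends over a product collar $-1\le t\le0$ in $W$. The metric depends on $b\in B$ only outside this collar, in the part of $W$ which we denote by $\{t\le-1\}$.

Locally over $B$, choose spin$^c$ structures and reference connections $A_b$ equal to the spin ones on $t\ge-1$. For a connection $A_b+a$, let $\theta(a)\in\mathbb R^d$ record the integrals of $a/i$ around the circles $S^1\times\mathrm{pt}$ in the components of $\partial W$, averaged over $S^2$. Modulo $2\pi$, this is independent of gauge and of the local choices. Moreover $2\theta$ is homotopic to $\mathrm{hol}$. So we must compare the solutions on $X$ with the solutions on $M'$ that satisfy $\theta=0$.

Take a cutoff $\psi$ equal to $1$ on $t\le-1$ and to $0$ on $t\ge0$, and perturbations $\eta_b$ supported in $t\le-1$. We use the equations
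$$D_{A_b+a}\Phi=0,\qquad d^+a=\zeta_b(\Phi):=\psi\,(\Phi\Phi^*)_0+\eta_b-\tfrac12F^+_{\det A_b}.$$
The scalar curvature is positive wherever $\psi<1$. The maximum principle therefore bounds $|\Phi|$, uniformly in $T$ and along the linear homotopy from $\psi$ to $1$. So the cutoff changes neither invariant.

On $t\ge0$ the Weitzenböck formula gives $\Delta|\Phi|^2+\epsilon|\Phi|^2\le0$ for a fixed $\epsilon>0$. Compare $|\Phi|^2$ with a multiple of $\cosh(2\delta(T-t))$, extended by a constant over the caps. For small $\delta>0$ this gives
$$|\Phi|\le Ce^{-\delta t},\tag{2}$$
uniformly in $T$, where we set $t=T$ on the caps. The same estimate holds for decaying solutions on $Z_\infty$.

**Step 2: the linear equation.** Choose a $b^+$-dimensional space $J$ of smooth self-dual forms, supported in $t\leq-1$, which pairs perfectly with the $L^2$ harmonic self-dual forms on $Z_\infty$. We claim that, for $T$ large or infinite, every self-dual form $\zeta\in L^5$ supported in $W$ has a unique decomposition
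$$\zeta=d^+G_T\zeta+\Pi_T\zeta,\qquad d^*G_T\zeta=0,\quad\theta(G_T\zeta)=0,\quad\Pi_T\zeta\in J.$$
Here $G_\infty\zeta$ is required to decay exponentially. We also claim that $\Pi_T-\Pi_\infty$ and $G_T-\varphi_TG_\infty$ tend to zero in norm, the latter as operators into $L^5_1(Z_T)$. The function $\varphi_T$ cuts off on $T-1\le t\le T$.

On $Z_\infty$ the operator $\mathcal D=d^*\oplus d^+$ is Fredholm on spaces with a small exponential weight [APS]. Its kernel is the image of $H^1(W,\partial W)\to H^1(W)$, which is zero. Its cokernel consists of the constants and the bounded harmonic self-dual forms. These forms decay, because $H^2(W)\to H^2(\partial W)$ is zero. Hence
$$\mathcal Da+(0,j)=(f,\zeta),\qquad j\in J,$$
has a unique decaying solution whenever the data are compactly supported and $\int f=0$.

Consider such data which are supported in $t\le1$ and have zero $\mathbb G$-average on $t\ge0$. The $\mathbb G$-average of $a$ on $t\geq0$ is then independent of $t$, hence zero. In particular $\theta(a)=0$. This proves the claim for $T=\infty$.

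For finite $T$, replacing $a$ by $\varphi_Ta$ creates an exponentially small error of zero average. On a cap with an infinite end, $\mathcal D$ is invertible on forms of zero average. Indeed, it is Fredholm there because the harmonic forms on $S^1\times S^2$ are invariant. Its kernel and cokernel vanish because $L^2$ harmonic forms are invariant under the connected group $\mathbb G$.

Solve away the error on the caps, and cut the correction off on $0\le t\le1$. The remaining error is a datum of the original kind, smaller by an exponential factor in $T$. A Neumann series now gives existence and convergence.

By unique continuation, forms supported in $W$ span $\operatorname{coker}d^+$ on $Z_T$. So $J$ maps onto this cokernel, and it does so isomorphically by dimension. Since $\theta$ is injective on $H^1(Z_T;\mathbb R)$, uniqueness follows. All these estimates hold locally uniformly in $b$, together with their $b$-derivatives.

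**Step 3: gluing.** For $\Phi\in L^5_1$ put
$$\Xi_T(b,\Phi)=\big(D_{A_b}\Phi+G_T\zeta_b(\Phi)\cdot\Phi,\ \Pi_T\zeta_b(\Phi)\big).$$
By Step 2, $\Xi_T^{-1}(0)/S^1$ is the parametrized moduli space of $E$ for one choice of caps. For the other it is $\theta^{-1}(0)\subset\mathcal M_c$. The map $\Xi_\infty$ is the same in both cases.

For generic $\eta$, the usual transversality argument makes the zeros of $\Xi_\infty$ regular, and they are irreducible since $b^+>d$. Estimate (2) and elliptic regularity show that they form finitely many $S^1$-orbits. The same estimates show that a sequence of zeros $(b_T,\Phi_T)$ with $T\to\infty$ has a subsequence satisfying
$$b_T\to b,\qquad \|\Phi_T-\varphi_T\Phi\|_{L^5_1(Z_T)}\to0,$$
where $(b,\Phi)$ is a zero of $\Xi_\infty$.

Conversely, fix such a zero and a slice for the $S^1$-action. Then $\Xi_T(b,\varphi_T\Phi)\to0$. Up to an error tending to zero, the derivative at this point is obtained by splicing two operators: the invertible derivative of $\Xi_\infty$ on the slice, and the spin Dirac operator on the caps. The latter and its tangential operator are invertible, by positive scalar curvature.

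Patching the inverses with slowly varying cutoffs, as in [Do, §3.3], gives inverses bounded uniformly in $T$. The second derivatives of $\Xi_T$ are also uniformly bounded. The inverse function theorem gives exactly one zero, which is regular, in a ball of radius independent of $T$. Thus for large $T$ both moduli spaces are in bijection with $\Xi_\infty^{-1}(0)/S^1$.

**Step 4: signs.** To find the sign of a zero, one deforms the derivative linearly to $D_{A_b}\oplus(0\colon T_bB\to J)$. One then uses the complex orientation of the Dirac part and the orientations of $B$, $J$ and $S^1$.

This deformation is by compact operators concentrated near $W$, up to exponentially small terms. So patching identifies the determinant lines on $Z_T$ and $Z_\infty$ along the whole deformation, and at its end the identification is complex linear on the Dirac part. Hence the bijections preserve signs. The elimination of $a$ in Step 2 does not involve $c$. These signs therefore agree with the usual ones up to a factor independent of $c$. ∎

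## 4. Construction of the bundles

### 4.1. Knot surgery

Regard $V=S^1\times D^2$ as the exterior of the unknot, with meridian $\mu=S^1\times\mathrm{pt}$. For $p\neq0$, let $C_p\subset V$ be the untwisted Whitehead double of the $(|p|,1)$-curve, which winds $|p|$ times around $V$. The knot $C_p$ is null-homologous in $V$ and unknotted in $S^3$.

Write $V_e$ for the result of $e$-surgery on $C_p$. Then $V_{1/q}$ is the exterior of a knot $K_{p,q}\subset S^3$. The lifts of $C_p$ to the infinite cyclic cover of $V$ have linking polynomial $\pm(t^p-2+t^{-p})$. So, for the appropriate sign of clasp, $K_{p,q}$ has Alexander polynomial
$$\Delta_{p,q}(t)=1+q(t^p-2+t^{-p}).$$

*Knot surgery* on a torus $F$ with neighbourhood $S^1\times V$ replaces this neighbourhood by $S^1\times V_{1/q}$. We identify cohomology groups using a homology equivalence $V_{1/q}\to V$ which is the identity near the boundary.

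Suppose that the complement of $F$ is simply connected. Then so is the new manifold, and so is the complement in it of a parallel torus. If moreover the manifold is closed with $b^+>1$, knot surgery multiplies $SW$ by $\Delta_{p,q}(e^{2F})$ [FS].

The next lemma is the round-handle argument of [G1, BS], with attention to framings.

**Lemma 4.1.** *Let $q$ be even, allowing $q=0$ and $V_{1/0}=V$. Consider*

* *surgery in $S^1\times V_{1/q}$ on the core of the filling solid torus, with its Seifert framing;*
* *surgery in $S^1\times V_0$ on the core of the filling solid torus, with a suitable framing independent of $q$.*

*The results are diffeomorphic relative to the boundary. Inside a simply connected spin manifold, the first surgery is connected sum with $S$. Hence, in a spin manifold, knot surgery with $K_{p,q}$ on a torus with simply connected complement is undone, relative to the boundary, by one stabilization.*

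*Proof.* The Seifert-framed 2-handle gives a cobordism from $V_{1/q}$ to $V_0$. Its product with $S^1$ consists of one 2-handle and one 3-handle. The middle level is the result of either surgery. The dual framings in $V_0$ differ by $q$ twists, so for even $q$ they agree in dimension four.

Every spin structure extends over a Seifert-framed 2-handle. A surgery on a circle in a simply connected spin 4-manifold, over which the spin structure extends, is connected sum with $S$. ∎

### 4.2. Moving knot surgeries

Let $M$ be admissible, with nuclei $N_1,N_2,N_3$. Join $N_1$ and $N_2$ by a tube to obtain a simply connected spin submanifold $Q$ disjoint from $N_3$. Everything in this section takes place inside $Q$.

Let $F\subset N_1$ be a regular fibre, with neighbourhood $\nu F=S^1\times V$. The section shows that $Q\setminus\nu F$ is simply connected. Replacing $\mu$ by $\mu+\partial D^2$ changes the spin structure induced on $\mu$ by its product framing. We can therefore choose the trivialization of $\nu F$ so that the spin structure of $Q\setminus\nu F$ extends over a 2-handle attached along $\mu$ with the product framing.

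Let $\Sigma$ be a torus with one boundary component, and let $\beta,\gamma\subset\Sigma$ be simple closed curves meeting once. Let $Y$ be the mapping torus of a Dehn twist along $\beta$. With the appropriate sign of twist, $Y$ is $V_0$ for $p=1$. The core of the filling torus is $\gamma$, and $\mu$ is the direction of the mapping torus.

To see this, write $S^1\times\Sigma$ as the exterior of one Borromean ring, with $0$-surgery on the other two. The curves $\beta$ and $\gamma$ are meridians of those two. Inserting the Dehn twist changes one framing to $\pm1$, and blowing that component down leaves the Whitehead link.

Choose $d$ disjoint discs in $D^2$, and replace the corresponding parallel solid tori in $V$ by copies $Y_1,\dots,Y_d$ of $Y$. This turns $M$ into a manifold $M'$ with $H_1(M';\mathbb Z)=\mathbb Z^d$, generated by $\gamma_1,\dots,\gamma_d$. The tori $S^1\times\gamma_i$ and $\mu\times\beta_i$ span $d$ hyperbolic planes, whose orthogonal complement is $H^2(M)$. From now on put $t=e^{2F}$. Then
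$$w:=SW(M')=\pm SW(M)\,(t-2+t^{-1})^d\neq0.\tag{3}$$

This is the computation in the proof of the knot surgery formula [FS]. By the formula of Morgan, Mrowka and Szabó [MMS], the invariants for slope $0$, summed over translates of $c$ by $2[S^1\times\gamma_i]$, are the differences of those for slopes $1$ and $\infty$. The adjunction inequality for $\mu\times\beta_i$ leaves at most one term in each sum. So each copy of $Y$ contributes the factor $\Delta_{1,1}-1$.

Fix $m\geq1$, an even integer $q$, and nonzero integers $p_{il}$ for $1\le i\le d$ and $1\le l\le m$. Choose an annulus
$$\mathcal A=(\mathbb R/\mathbb Z)\times[0,m]\subset\Sigma$$
parallel to $\beta$, disjoint from the support of the twist, and meeting $\gamma$ in $\{1/2\}\times[0,m]$. Then $S^1\times Y_i$ contains $F\times\mathcal A$.

For $s=(s_{il})$ in $B=(\mathbb R/\mathbb Z)^{dm}$, perform knot surgery with $K_{p_{il},q}$ on the torus
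$$F\times\{(s_{il},\,l-\tfrac12)\}\subset S^1\times Y_i,$$
for all $i$ and $l$, using translation-invariant framings. This defines a bundle $E'\to B$ whose fibres contain $S^1\times Y_{i,s}$. Collapsing the knot exteriors to solid tori gives a smooth fibrewise homology equivalence
$$\rho\colon E'\to B\times M'.$$

At $s=0$ the points $(0,l-\frac12)$ lie in a collar of $\partial\Sigma$ disjoint from $\beta\cup\gamma$. By Lemma 4.1, surgery on the suitably framed circles $\gamma_i$ in this fibre gives a knot-surgered copy of $M$, summed with $dS$. By the same lemma this manifold is $X=M\#dS$.

### 4.3. Circles in the family

The moving tori cross the $\gamma_i$, so we cannot use these circles in every fibre.

**Lemma 4.2.** *The bundle $E'$ contains a subbundle $B\times\coprod_d(S^1\times D^3)$, inside the part coming from $Q$, with the following properties. The image under $\rho$ of the $i$-th family of cores is homotopic to the constant family $\gamma_i$. Over $s=0$, the framed cores are isotopic to the framed circles $\gamma_i$.*

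*Proof.* We first obtain topologically embedded circles, as graphs over the $S^1$ factor, and then smooth them.

**Step 1: a topological handle.** The curve $\mu$ bounds an immersed disc in $Q\setminus\nu F$. Its homological self-intersection relative to the product framing is even, by our choice of trivialization. The form on $H_2(N_2)$ is hyperbolic. By adding classes from it, we make the self-intersection zero and give the disc an algebraically dual sphere of square zero.

Freedman's disc embedding theorem [FQ, §5.1] then gives a flat topological disc with the product framing. So there is a topological 2-handle in $Q\setminus\nu F$ attached along $[0,1]\times\mu\times I$, where $[0,1]\subset S^1$ and $I\subset\partial D^2$ are arcs. Take $d$ disjoint subarcs of $I$ and join them to our $d$ discs by disjoint bands in $D^2$. This gives disjoint handles, one for each $Y_i$.

We may now fix $i$ and drop it from the notation. Let $Y_s^+$ be $Y_s$ with a three-dimensional 2-handle attached along $\mu$, and define $Y^+$ likewise. We have constructed topological embeddings
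$$\Psi\colon[0,1]\times Y_s^+\to E'_s.$$
They extend the smooth inclusions of $[0,1]\times Y_s$ and are independent of $s$ on the handle.

**Step 2: a family of loops.** The map $\rho\colon Y_s^+\to Y^+$ is a homotopy equivalence. Indeed, each knot group is normally generated by a curve homotopic to $\mu$, so it dies in $Y_s^+$. Thus $\rho$ is an isomorphism on $\pi_1$, and the knot exteriors lift to the universal cover. Mayer–Vietoris then shows that the map of universal covers is a homology equivalence.

Hence there is a continuous family of based loops $\lambda_s\colon[0,1]\to Y_s^+$, for $s\in B$, with $\rho\lambda_s$ homotopic to the constant family $\gamma$. Take the base point in the fixed collar of $Y_s$, and take the loops constant near their ends. Close up the graph $\tau\mapsto\Psi(\tau,\lambda_s(\tau))$ along the rest of $S^1$.

This is a family of topologically embedded circles. It has the required homotopy class, because the $S^1$ factor is null-homotopic in $Q\setminus\nu F$.

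**Step 3: a normal form.** Choose an open chart $\mathbb R^3\subset\operatorname{int}Y_s^+$, independent of $s$, with coordinates $(x,y,z)$. Choose it to meet the handle in $\{x^2+y^2\le1/4\}$, with the core disc in $z=0$.

Deform $\lambda$ into the union of $Y_s$ and the core disc, transversely to the centre of that disc. The preimage of the centre is a closed submanifold $\Gamma\subset B\times(0,1)$ of codimension two, framed by the $x$ and $y$ directions.

The compression theorem [RS] says that a compact submanifold of $B\times\mathbb R$ of codimension at least two, equipped with a normal vector field, can be isotoped to make that field vertical. Apply it to the $y$ direction. Since the bundle of $Y_s^+$ is trivial near the handle, the isotopy induces a homotopy of $\lambda$.

By uniqueness of tubular neighbourhoods we may therefore assume that $\lambda$ is smooth and has the following form. For some $\delta>0$ there is an embedding
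$$\Gamma\times[-5,5]^2\to B\times(0,1),\qquad(g,x,y)\mapsto\big(b(g,x),\,\tau(g)+\delta y\big),$$
on whose image $\lambda=(x,y,0)$. Elsewhere $\lambda_s$ takes values in $Y_s$. Thus a loop enters the handle only along straight chords, traversed in disjoint time windows $[\tau-5\delta,\tau+5\delta]$.

**Step 4: smoothing.** It remains to replace the arcs
$$k_{\tau,x}(y)=\Psi\big(\tau+\delta y,(x,y,0)\big),\qquad |x|,|y|\le1,$$
by smooth ones. These arcs depend on only two parameters, whatever the dimension of $B$. They are already smooth near their endpoints, and are smooth embeddings for $|x|$ near $1$.

For an open interval $I$, put $U(I)=\Psi(I\times\{|y|\le1\})$. This is a contractible smooth 4-manifold with boundary. By Dax's theorem [Da, Kos], the space of neatly embedded arcs with prescribed ends in a simply connected 4-manifold $U$ is connected, with fundamental group $\pi_2(U)$. For $U(I)$ this space is therefore simply connected.

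Subdivide the range of $\tau$ by points $\tau_j$ at most $\delta$ apart. Over each edge $\{\tau_j\}\times[-1,1]$, choose a path of smooth arcs in $U((\tau_j-2\delta,\tau_j+2\delta))$. Extend over each square inside $U((\tau_j-2\delta,\tau_{j+1}+2\delta))$. Throughout, retain the given germs at the endpoints, and the given arcs for $|x|$ near $1$.

The new arc with parameters $(\tau,x)$ lies in $U((\tau-3\delta,\tau+3\delta))$. This set meets the original circle only in $k_{\tau,x}$, and it is disjoint from the corresponding sets for the other chords. We obtain a smooth family of embedded circles. It is homotopic to the old family because the sets $U(I)$ are contractible.

**Step 5: framings.** The manifold $Y$ has a framing which is constant on $\mu\times\mathcal A$, since the derivative of a Dehn twist is unipotent. This framing extends over the knot exteriors, because its spin structure does and $\pi_2SO(3)=0$. By translation invariance we get a framing of the vertical tangent bundle over the family $S^1\times Y_s$.

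After twisting along $\mu$ by the generator of $\pi_1SO(4)$ if necessary, this framing extends over the handle. The normal bundle of our family of circles is then the pullback of $TS^3$ under the unit tangent map, so it is trivial.

Finally, homotopic links in a 4-manifold are isotopic, and we can alter the framing by a loop in $SO(3)$. This gives the assertion over $s=0$. ∎

Fibrewise surgery now gives a bundle $X\to E\to B$. Its monodromy on $H^2(X)\cong H^2(M')$ is trivial, and it contains $B\times N_3$.

## 5. The Seiberg–Witten classes of the bundles

Let $u_{il}\in H^1(B;\mathbb Z)$ be the coordinate classes, and put $\Delta_{il}=\Delta_{p_{il},q}(t)$.

**Proposition 5.1.** *For the bundle $E$,*
$$\sum_c\mathbb{SW}(c)\,e^c=\pm\,w\prod_{i=1}^d\Big(\sum_{l=1}^m u_{il}\;t\frac{d\Delta_{il}}{dt}\prod_{h\ne l}\Delta_{ih}\Big).$$

We use the following results of Taubes [T2]. Let $\omega_0$ be a constant 2-form on a flat $T^3$ whose class is not a real multiple of an integral class. Perturb the equations by the self-dual part of a closed form equal to $\omega_0$ on all cylinders.

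**(T1)** The torsion spin$^c$ structure on $T^3$ has a unique solution up to gauge. It is constant, irreducible and nondegenerate. Every finite-energy solution on $\mathbb R\times T^3$ is equivalent to it [T2, Proposition 4.4].

**(T2)** On a manifold with such ends, a finite-energy solution has a relative Chern class $z$, defined using the limiting spinor and the constant framing. After a generic compactly supported perturbation the moduli spaces are regular. In formal dimension zero there are finitely many solutions below any energy bound. Their signed count is an element $\sum\pm e^z$ of the corresponding Novikov ring.

**(T3)** Join such pieces by necks of length tending to infinity. Solutions of bounded energy subconverge to tuples of solutions on the pieces. Along the necks, away from the pieces, they are uniformly close to the constant solution. In formal dimension zero each tuple glues to exactly one solution, which is regular. Up to an overall sign, its sign is the product of the signs in the tuple.

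*Proof of Proposition 5.1.* It suffices to evaluate both sides on a coordinate $d$-torus $B_0\subset B$. We compute $\deg(\mathrm{hol})$ over $B_0$ and apply Proposition 3.1.

Cut the fibres of $E'$ along the 3-tori $F\times(\mathbb R/\mathbb Z)\times\{l\}$, for $0\le l\le m$, in each copy of $Y$. This produces homology cylinders $A_{il}$, each containing one knot surgery, and one remaining piece $A_0$. The pieces do not depend on $s$. The parameter $s_{il}$ only changes the gluing of $A_{il}$, by a translation on both of its boundary components. Give the pieces fixed metrics, flat near the boundary, and insert long necks.

Suppose first that $c$ is nonzero on one of the 3-tori. The unperturbed equations on that flat torus have no solution. So the moduli space is empty for long unperturbed necks, and $c$ contributes nothing.

For the other $c$, choose a closed form $\omega$ on $M'$ with
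$$\omega(F)=1,\qquad\omega(\mu\times\beta_i)=\sqrt2,$$
which on each $F\times\mathcal A$ is pulled back from a constant form on $T^3$. Perturb the equations by $\rho^*\omega$. This form is fixed on each piece, and its cohomology class is independent of $s$. So for fixed $c$ the energy is bounded uniformly in $s$ and in the neck length.

Given this bound, the convergence in (T3) is proved on the pieces and necks separately. It is therefore uniform in the gluing translations. The moduli spaces of the homology cylinders have dimension zero, so the relevant ones of $A_0$ do too.

For long necks, and after an arbitrarily small further perturbation, we obtain a finite decomposition into open and closed subsets
$$\mathcal M_c=\coprod_x\mathcal M_x .$$
Here $x$ runs over tuples of solutions on the pieces, with relative classes $z_0$ and $z_{il}$ summing to $c$. Applying (T3) to one fibre shows that $\mathcal M_x\to B_0$ has degree $\operatorname{sign}(x)$.

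Next we compute the holonomy on $\mathcal M_x$. On each piece, the slice theorem identifies the universal determinant line bundle with the determinant bundle of the irreducible solution in $x$. On the necks the spinor trivializes it. On the overlaps this trivialization is close to the one defining the relative classes, which is translation invariant. So the Chern class of the universal determinant bundle on $\mathcal M_x\times_BE'$ is pulled back from the class on $E'$ obtained by extending $z_0$ and the $z_{il}$ by zero and adding them.

The $i$-th holonomy map represents the integral of this Chern class over the $i$-th circle. By Lemma 4.2 we may compute the integral in $B\times M'$, over the constant circle $\gamma_i$. The class $z_0$ is pulled back from $M'$ and contributes nothing.

The class $z_{il}\in H^2(A_{il},\partial A_{il})\cong H_2(T^3)$ is dual to a cycle which is translated by $s_{il}$. Write it as $a_{il}F$ plus a combination of tori containing the $\beta$ direction. As $s_{il}$ goes once around its circle, this cycle sweeps out $a_{il}[T^3]$. That class meets $\gamma_i$ algebraically $a_{il}$ times, and misses the other circles. Hence the $i$-th holonomy class on $\mathcal M_x$ is $\sum_la_{il}u_{il}$, up to a fixed sign. It follows that
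$$\sum_c\deg(\mathrm{hol})\,e^c=\pm\sum_x\operatorname{sign}(x)\,e^{z_0+\sum z_{il}}\Big\langle\prod_i\sum_la_{il}u_{il},\,[B_0]\Big\rangle.\tag{4}$$

It remains to identify the counts on the pieces. By (T1) and (T3), applied with product cylinders in place of the $A_{il}$, the count of $A_0$ maps to $\pm w$.

To find the count of $A_{il}$, insert it into the neck of $K3=E(1)\#_FE(1)$. This performs knot surgery on $K3$. Both sides of the neck are simply connected, so $H_2(T^3)$ injects into $H_2(K3)$, and $\omega_0$ extends. Since $SW(K3)=1$, (T3) and the knot surgery formula show that the count of $A_{il}$ is $\pm\Delta_{il}$.

Weighting this count by $a_{il}$ turns it into $\pm2t\,d\Delta_{il}/dt$. Substitute in (4) and divide by $2^d$. ∎

Put $v_{il}=p_{il}u_{il}$. Proposition 5.1 gives
$$\sum_c\mathbb{SW}(c)e^c=\pm q^d(L+qL'),\qquad L=w\prod_{i=1}^d\sum_{l=1}^m v_{il}\,(t^{p_{il}}-t^{-p_{il}}),\tag{5}$$
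where $L'$ is polynomial in $q$. Write $w=\sum w_\kappa e^\kappa$.

## 6. Proofs of Theorems A and B

### Proof of Theorem A

Fix an isometry $H^2(M')\cong H^2(X)$. Since $M$ is indefinite, every isometry of $H^2(X)$ is induced by a diffeomorphism [Wa]. So for every choice of knots we can identify the fibre of $E$ with $X$ compatibly with this fixed isometry.

Choose $\kappa_0$ with $w_{\kappa_0}\ne0$. Choose $N$ so large that no two classes in the support of $w$ differ by a nonzero multiple of $2NF$. Put
$$c_j=\kappa_0+2jNF\qquad(j\ge1).$$

Fix $r$ and $n$. We show that the monomials in $\mathbb{SW}(c_1),\dots,\mathbb{SW}(c_r)$ with all exponents at most $n$ are linearly independent. If $d$ is odd, we take $n=1$.

Let $m=rn$, and index $l$ by pairs $(j,a)$ with $j\le r$ and $a\le n$. Consider the affine space of parameters defined by
$$\sum_ip_{i,(j,a)}=jN.$$
The exponents occurring in $L$ have the form
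$$\kappa+2\sum_i\varepsilon_ip_{i,l_i}F,\qquad \varepsilon_i=\pm1.$$
Such an expression is constant on the affine space only if all the $l_i$ agree and all the $\varepsilon_i$ agree. Choose an integer point, with nonzero coordinates, at which none of the finitely many nonconstant expressions equals any of $c_1,\dots,c_r$.

By the choice of $N$, the coefficient of $e^{c_j}$ in $L$ is then
$$w_{\kappa_0}\sum_{a=1}^n\prod_{i=1}^dv_{i,(j,a)}.$$
The monomials under consideration in these classes are nonzero in the exterior algebra $H^*(B;\mathbb Q)$. They have distinct multidegrees, so they are independent.

Independence is the nonvanishing of a minor. By (5), it therefore holds for the actual classes of $E$ for all but finitely many even $q$. So it holds in $H^*(B\mathrm{TDiff}(X);\mathbb Q)$.

If $d=n=1$, the classes $\mathbb{SW}(c_j)$ span $H^1(T^r;\mathbb Q)$. Hence the monodromy $\mathbb Z^r\to\pi_0\mathrm{TDiff}(X)$ is injective. ∎

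### Proof of Theorem B

**A nonzero characteristic number.** Suppose $r\ge4$. Take $m=r$, so that $\dim B=k$. Put $P_j=\sum_ip_{ij}$ and
$$\Omega=\{(x+2P_1y,\dots,x+2P_ry):x,y\in H^2(X;\mathbb Z),\ y\ne0\}.$$
By (1) and (5),
$$\langle\Theta_\Omega,[B]\rangle=q^{k}\big(C+O(q)\big),$$
where the bracket is a polynomial in $q$ and $C$ is computed from $L$.

A nonzero term of $C$ uses every $v_{il}$ exactly once. It is therefore given by classes $\kappa_j$ in the support of $w$, signs $\varepsilon_{ij}$, and permutations $\pi_1,\dots,\pi_d$ of $\{1,\dots,r\}$, such that the classes
$$c_j=\kappa_j+2\sum_i\varepsilon_{ij}\,p_{i,\pi_i(j)}F$$
form a tuple in $\Omega$. Membership in $\Omega$ implies
$$(P_h-P_1)(c_j-c_1)=(P_j-P_1)(c_h-c_1)\quad\text{for all }j,h.\tag{6}$$
There are finitely many choices of $(\kappa,\varepsilon,\pi)$. Choose positive integers $p_{ij}$ such that (6) holds only when it is an identity of polynomials in the $p_{ij}$. We can do this with $|P_2-P_1|$ as large as we wish.

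Suppose (6) is an identity. The linear forms $P_j-P_1$, for $j\geq2$, are independent. So $c_j-c_1=(P_j-P_1)y$ for a constant rational class $y$. Comparing constant terms shows that all the $\kappa_j$ are equal.

Comparing linear terms gives $y=2\lambda F$ for some $\lambda\in\mathbb Q$. It also shows that, for each $i$, the linear form
$$\varepsilon_{ij}\,p_{i,\pi_i(j)}-\lambda p_{ij}$$
is independent of $j$. A given variable can occur in this form for at most two values of $j$. Since $r>2$, the form is zero. Thus every $\pi_i$ is the identity, and all the $\varepsilon_{ij}$ equal $\lambda=\pm1$.

Conversely, these tuples do lie in $\Omega$. Since $r$ is even,
$$C=\pm2\prod_{i,j}p_{ij}\cdot\sum_\kappa w_\kappa^{\,r}\neq0,\tag{7}$$
where the sign depends only on the orientation of $B$.

If $M=K3$ and $r=2$, use instead $\Omega=\{(2P_1y,2P_2y):y\neq0\}$, and replace (6) by $P_2c_1=P_1c_2$. As an identity this forces $\kappa_1=\kappa_2=0$, every $\pi_i$ to be the identity, and all signs to agree. So (7) holds with $w_0^2$ in place of the sum, and $w_0\ne0$ by (3).

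**Topologically and stably trivial classes.** As in [Ru, KL], we compare two bundles. Perform knot surgery with $K_{p_*,2}$ on a fibre $F_3$ of $N_3$, obtaining $N_3^*$. Let $E^*$ be $E$ with $B\times N_3$ replaced by $B\times N_3^*$. By Lemma 4.1 its fibre is again $X$. Proposition 5.1 holds for $E^*$ with
$$w^*=w\cdot\big(2e^{2p_*F_3}-3+2e^{-2p_*F_3}\big).$$

Choose $p_*$ so large that the three translates of the support of $w$ are disjoint. Then choose the $p_{ij}$ generically for $w^*$. The constant (7) for $E^*$ is $(2^{r+1}+3^r)C$, or $9C$ when $r=2$. In either case it differs from $C$.

Remove a fixed ball from a collar of $\partial N_3$ in both bundles, and put
$$\xi=[E^*]-[E]\in H_k(B\mathrm{Diff}_\partial(X^\circ);\mathbb Q).$$
Then $\Theta_\Omega(\xi)\ne0$ for all but finitely many even $q$.

The simply connected manifolds $N_3$ and $N_3^*$ have the same homology-sphere boundary and isomorphic even forms. So they are homeomorphic relative to a collar of the boundary [Bo]. By Lemma 4.1, their punctured versions become diffeomorphic relative to the boundary after one stabilization. Extending these maps by the identity gives isomorphisms of bundles. Hence $\xi$ has property 2.

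**Infinitely many classes.** Construct pairs $(\xi_1,\Theta_1),(\xi_2,\Theta_2),\dots$ in this way. At stage $n$, only finitely many $c$ have $\mathbb{SW}(c)\ne0$ on the earlier bundles. Take $|P_2-P_1|$ so large that no nonzero difference of these classes is divisible by it. By (1), $\Theta_n(\xi_j)=0$ for $j<n$, while $\Theta_n(\xi_n)\ne0$.

So every nontrivial linear combination of the $\xi_j$ is detected by some $\Theta_n$. The classes $\Theta_n$ are defined on $B\mathrm{Diff}^+(X)$, and on $\mathrm{MCG}(X)$ if $d=1$. This gives property 1. Lemma 2.1 gives property 3. ∎

## 7. Proof of Theorem C

It suffices to show that $X_n\cong M\#S$, with $M$ admissible, whenever $n$ is large and $b^+(X_n)$ is even. Indeed, we then have $X_{n+1}\cong M\#2S$. We follow the strategy of [HKW, KL].

Consider pairs $(P,F)$, where $P$ is a closed simply connected spin symplectic 4-manifold and $F$ is a symplectic torus of square zero with simply connected complement. This class is closed under fibre sum [G2]: we glue compatibly with the spin structures, and take a parallel copy of $F$ as the new torus. The vector $(c_1^2/8,\sigma/16)$ is additive under this operation. We use three members of the class.

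* The $K3$ surface has vector $(0,-1)$. We use a symplectic form for which the fibres of its three nuclei are symplectic [G2].
* Park [Pa] constructs a member $Z$ of positive signature; see also [Au, Theorem 4.2]. Its vector $(u,v)$ has $u,v>0$.
* There is a member $U$ with vector $(1,-4)$, constructed as follows.

In the product of two genus-two surfaces with standard curves $a_1,b_1,a_2,b_2$, take the tori
$$a_1\times a_1,\quad b_1\times a_2,\quad a_2\times b_1,\quad b_2\times b_2 .$$
They are disjoint, Lagrangian and homologically independent. So they are symplectic for a perturbed form [G2, Lemma 1.6]. Their fundamental groups normally generate that of the product. Spin fibre sum with $K3$ along each of them gives a simply connected manifold $U$. A fibre of an unused nucleus serves as $F$.

Members of this class satisfy the Mandelbaum–Gompf relation [G1]:
$$(P\#_FP')\#S\cong P\#P'\#2S.\tag{8}$$
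Indeed, the standard cobordism from $P\sqcup P'$ to $P\#_FP'$ is spin. It has one 1-handle, two 2-handles and one 3-handle. Both sides of (8) describe the level just below the 3-handle.

Write $\sigma(X_0)=16j-\ell$ with $\ell\ge0$, where $\ell=0$ exactly when $X_0$ is spin. Fix $h$ with $hv-4u-j\ge2$. For $0\le i<u$, let $P_i$ be the fibre sum of $h$ copies of $Z$, $i$ copies of $U$, and $hv-4i-j$ copies of $K3$. Let $Z_0$ be the fibre sum of $Z$ and $v$ copies of $K3$, so that $Z_0$ has vector $(u,0)$.

The fibre sum of $P_i$ and $N$ copies of $Z_0$ has vector $(hu+i+Nu,\,j)$. Let $M_{i,N}$ be its $\ell$-fold blow-up. This manifold has the same signature and parity as $X_0$, and
$$b^+(M_{i,N})=2(hu+i+Nu-2j)-1.$$
These numbers include every sufficiently large odd integer. The manifold $M_{i,N}$ contains at least four unused nuclei. It is symplectic, so $SW(M_{i,N})\neq0$ by Taubes [T1]. Hence it is admissible.

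By (8),
$$M_{i,N}\#S\cong P_i\#\ell\,\overline{\mathbb{CP}}{}^2\#NZ_0\#(N+1)S.$$
By Wall's theorem [Wa], closed simply connected 4-manifolds of the same signature and parity become diffeomorphic after adding suitable numbers of copies of $S$. In particular, $Z_0\#n_1S$ is a connected sum of copies of $S$ for some $n_1$.

For $N\geq n_1$ we can therefore replace the summands $Z_0$ by copies of $S$, one at a time. Wall's theorem for the finitely many manifolds $P_i\#\ell\,\overline{\mathbb{CP}}{}^2$ then shows that, for all large $N$, we have $M_{i,N}\#S\cong X_n$, with $n$ determined by $b^+$. This covers every large $n$ with $b^+(X_n)$ even. ∎
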